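# Constant lists and optimal proximity gaps for Reed–Solomon codes beyond the Johnson radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Reed–Solomon codes of length $n$ on arbitrary evaluation domains, in characteristic zero or at least $Cn$. At every rate, in an explicit range extending beyond the Johnson radius, we prove that all codewords close to a line of received words lie on a bounded number of lines in the code. Hence the list size is $O(1)$, and the mutual correlated agreement error with a loss of $s$ coordinates is $O(n/((s+1)q))$. Both bounds are optimal up to constants. The best previous bounds beyond Johnson were $O(n)$ and $O(n^2/q)$. We also extend the $O(1/q)$ error of affine combiners beyond Johnson.

## 1. Results

Let $\mathcal D$ be a set of $n$ elements of a field $\mathbb F$, and let $d\le\rho n$. Given words $y_0,\dots,y_\ell:\mathcal D\to\mathbb F$, put $y_z=\sum_k z^ky_k$.

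- A pair $(z,P)$ is *close* if $\deg P\le d$ and $P$ agrees with $y_z$ on at least $an$ points.
- A *code curve* is a set $\{(z,\sum_{k\le\ell} z^kF_k):z\in\mathbb F\}$ with all $\deg F_k\le d$.
- A challenge $z$ is *$s$-exceptional* if some close pair $(z,P)$ lies on no code curve satisfying $(F_k(x))_k=(y_k(x))_k$ at all but $s$ of the agreement points of $P$.

Over $\mathbb F_q$, the *mutual correlated agreement (MCA) error with loss $s$* is the largest possible fraction of $s$-exceptional challenges. The Johnson threshold is $a=\sqrt\rho$.

### Previous work

For $a>\sqrt\rho$, lists have constant size and proximity gaps hold with error $O(n/q)$ [BCIKS, BCHKS]. With loss $\varepsilon n$, correlated agreement with error $O(1/q)$ is known for $a>\rho^{1/3}$ [BGKS]. Chiesa, Weissenberg, Yogev and Zheng [CWYZ] obtain error $O(1/q+n^2/q^2)$ with loss one for $a>\sqrt\rho$, using the affine combiner $y_0(x)+(\alpha+\beta x)y_1(x)$.

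Beyond Johnson, in large characteristic, the hidden-derivative method gives lists of size $n^{O(1)}$ and error $n^{O(1)}/q$ for every $a>\rho$ [BCPZZ, Jer]. In the range reached by one derivative, Dao, Kominers and Thaler [DKT] obtain list size $O(n)$ and error $O(n^2/q)$. Gabizon [Gab] also obtains linear lists.

Constant lists beyond Johnson are known for random evaluation points [BGM, AGL], and for specially constructed ones (see [AGG, §1]). To my knowledge they were not known for arbitrary domains, or for the multiplicative subgroups used in proof systems.

### New results

Call $(\rho,a)$ *admissible* if $0<\rho<a<1$ and, for some $0<b<a/\rho$,
$$\int_0^b\frac{(a-\rho t)^2}{2\rho}\,dt>\int_0^1\big[(1-t)b-(1-2t)^+(b-t)^+\big]\,dt.\tag{1}$$
This open condition is the dimension count for interpolation with one hidden derivative, a method due to [BCPZZ, DKT, Gab].

For $b\le1$ the right side is at most $b/2-b^2/2+b^3/3$. Taking $b=3(1-a)/(4-2\rho)$ shows that (1) holds whenever
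$$a>a_1(\rho):=\frac{3\rho+2\sqrt{\rho(2-\rho)(5-\rho)}}{8-\rho}.$$
We have $a_1(\rho)<\sqrt\rho$ at every rate; for example, $a_1(1/4)<0.469$. As $\rho\to0$, condition (1) allows $a=(1+o(1))\sqrt{\rho/2}$.

**Theorem A.** Let $(\rho,a)$ be admissible and $\ell\ge1$. There is $C=C(\rho,a,\ell)$ with the following property. If $\mathbb F$ has characteristic zero or at least $Cn$, then for every domain and all words $y_0,\dots,y_\ell$, the close pairs are covered by $C$ code curves.

**Corollary.** Let $(\rho,a)$ be admissible, and let the characteristic be zero or at least a sufficiently large constant times $n$. Then, on every domain:

1. Every word agrees on $an$ points with only $O(1)$ polynomials of degree at most $\rho n$.
2. Over $\mathbb F_q$, the MCA error with loss $s$ is $O\big(n/((s+1)q)\big)$, for every $s\ge0$.
3. Over $\mathbb F_q$ and for large $n$, the affine combiner of [CWYZ] has MCA error $O(1/q+n^2/q^2)$ with loss one.

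Part 2 matches the lower bound of [CWYZ, Proposition 6.1] for every $s<an-d-1$. In particular, ordinary scalar combiners have error $O(1/q)$ with loss $\varepsilon n$.

Some hypothesis on the characteristic is necessary. In characteristic two, part 2 fails even within the Johnson radius [CWYZ, Proposition 6.3], and part 1 fails just beyond it [AGG].

Theorem A follows from a statement about differential equations that holds at any distance from capacity.

**Theorem B.** Let $0<\rho<a<1$ and $\ell,\Delta\ge1$. There is $C$ such that the following holds in characteristic zero or at least $Cn$. Let $Q(X,Z,Y_0,Y_1)\ne0$ have degree at most $\Delta n$ in $X$ and at most $\Delta$ in the other variables. Among any $C$ close pairs with distinct $z$ that satisfy $Q(X,z,P,P')=0$, some $\ell+2$ lie on one code curve.

**Limitations.** The proof uses compactness and gives no explicit constants, so it yields no concrete security parameters. Theorem A does not reach capacity. That would follow from a version of Theorem B for equations of higher order, which I have not proved.

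**Method.** A sequence of counterexamples has a limit: a differential function field with a height. If the limiting equation is essentially linear, two determinant estimates contradict $a>\rho$ (§5). Otherwise its general solution has movable singularities. From these we construct a function that has degree $o(n)$ on the polynomial solutions (§6), in the spirit of Malmquist's theorem. Differentiating with respect to that function then produces more zeros than poles (§4).

## 2. Theorem B implies the other results

**Lemma 1.** If $(\rho,a)$ is admissible, all close pairs satisfy one equation as in Theorem B, with $\Delta=\Delta(\rho,a,\ell)$.

*Proof.* Fix a large $m$ and put $B=\lfloor bm\rfloor$. Use the monomials $X^iY_0^jY_1^k$ with $k\le B$ and $i+\rho n(j+k)<amn$, with coefficients in $\mathbb F[Z]$.

For each $x\in\mathcal D$, substitute $X=x+T$ and $Y_0=y_Z(x)+TU$. For $t<m$, require the coefficient of $T^t$ to be divisible by $(U-Y_1)^{m-t}$. That coefficient has bidegree at most $(t,B)$ in $(U,Y_1)$. So this imposes at most
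$$(t+1)(B+1)-(2t+1-m)^+(B+1-m+t)^+$$
linear conditions, with coefficients of bounded $Z$-degree.

Divided by $m^3n$, the number of monomials is at least the left side of (1), and the number of conditions is at most the right side, up to errors that vanish as $m\to\infty$. Hence there is a solution $Q\ne0$ of bounded $Z$-degree.

At an agreement point of a close pair, $U=(P(x+T)-P(x))/T$ is congruent to $P'(x+T)$ modulo $T$. Thus $Q(X,z,P,P')$ has at least $amn$ zeros, counted with multiplicity. Its degree is smaller, so it vanishes. ∎

*Proof of Theorem A and the Corollary.* Let $P_1,\dots,P_N$ be distinct members of the list of $y_0$. Take $\ell=1$ and $y_1=0$, and adjoin independent transcendentals $z_1,\dots,z_N$ to $\mathbb F$. The pairs $(z_j,P_j)$ are close and no three are collinear. Lemma 1 and Theorem B bound $N$, which proves part 1.

For general words, choose a maximal set of close pairs with distinct $z$ and no $\ell+2$ on a code curve. Its size is bounded. Every other close pair either lies on the code curve through $\ell+1$ chosen pairs, or shares its $z$ with a chosen pair. Part 1 bounds the number of the latter. This proves Theorem A.

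On a fixed code curve, a point with $(F_k(x))_k\ne(y_k(x))_k$ is an agreement point for at most $\ell$ values of $z$. So each curve accounts for at most $\ell n/(s+1)$ exceptional challenges. This proves part 2.

For part 3, choose an admissible $(\rho',a')$ with $\rho'>\rho$ and $a'<a$. For each $\beta$, apply Theorem A to the words $y_0+\beta xy_1$ and $y_1$. Covering lines with fewer than $1/(a-a')$ close pairs contribute $O(q)$ challenges $(\alpha,\beta)$ in total.

Any other covering line $F+\alpha G$ agrees with both words on $a'n$ common points. Then $F_0=F-\beta XG$ and $G$ lie in the lists of $y_0$ and $y_1$ at parameters $(\rho',a')$. So only $O(1)$ pairs $(F_0,G)$ occur over all $\beta$. By [CWYZ, Lemma 4.4], for each fixed pair the candidate $F_0+(\alpha+\beta X)G$ is exceptional for at most $\max\{q,\binom n2\}$ challenges. ∎

## 3. The limit field

Suppose Theorem B fails. For each $\nu$ take a counterexample with $C=\nu$, over an algebraically closed field $\mathbb F_\nu$. Any $\ell+2$ of its pairs with the same agreement set would lie on a code curve, so $n=n_\nu\to\infty$. Fix a nonprincipal ultrafilter on $\mathbb N$. Limits over $\nu$ or $j$, and "almost all" such indices, refer to it.

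### Fields and heights

Let $K$ be the field of sequences $c_\nu\in\mathbb F_\nu(X)$ of degree $O(n)$, modulo the ultrafilter. It has characteristic zero and a derivation $\partial=d/dX$. Let $A_s$ consist of its polynomials with $\lim \deg c_\nu/n\le s$.

The *height* $h(c_1:\dots:c_M)$ is the limit of $1/n$ times the degree of the corresponding map $\mathbb P^1\to\mathbb P^{M-1}$. Write $h(c)=h(1:c)$.

The field $K$ contains:

- $\Lambda=\prod_{x\in\mathcal D}(X-x)$ and $X_s=X^{\lfloor sn\rfloor}$;
- interpolants $y_k\in A_1$ of the words, and the coefficients of $Q$;
- infinitely many pairs $(z_j,P_j)$.

In the ultrapower of $K$ over $j$, put $z=(z_j)$, $Y=(P_j)$ and $y=\sum z^ky_k$. Define
$$K_1=K(z),\qquad L=K(z,Y,Y').$$
A field is algebraically closed in its ultrapower, so $z$ is transcendental over $K$. Since $Q(z,Y,Y')=0$, the field $L$ has transcendence degree at most one over $K_1$ and is closed under $\partial$.

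Each $f\in L$ has values $f(j)\in K$. Put
$$h_*(f_1:\dots:f_M)=\lim_jh(f_1(j):\dots:f_M(j)),$$
and let $R_s$ consist of the $f\in L$ with $f(j)\in A_s$ for almost all $j$. Then
$$z\in R_0,\quad Y\in R_\rho,\quad R_sR_t\subseteq R_{s+t},\quad \partial R_s\subseteq R_s,$$
and tuples in $R_s$ have $h_*\le s$.

Let $R=\bigcup R_s$. If $f$ is integral over $K_1[g]$ for some $g\in R$, then a nonzero $K_1$-multiple of $f$ lies in $R$, because $\mathbb F_\nu[X]$ is integrally closed.

Elements of $K_1$ are sequences in $\mathbb F_\nu(z)(X)$ of bounded $z$-degree. We extend $h$ to $K_1$ using the degree in $X$, and to its finite extensions using the normalized Weil height.

### Places

The next construction comes from the theory of globally valued fields [BDHS].

**Lemma 2.** Let $E$ be a countable subfield of a finite extension of $K_1$. There is a finite measure space of nonarchimedean absolute values $v$ on $E$, trivial on $\mathbb Q$, such that
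$$h(c_1:\dots:c_M)=\int\log\max_i|c_i|_v\,dv.$$
The same holds for countable subfields of $L$, with $h_*$ in place of $h$. In particular, $\int\log|c|_v\,dv=0$ for $c\ne0$.

*Proof.* Enumerate $E^\times$ as $c_1,c_2,\dots$. For a place $x$ at level $\nu$, put
$$w(x)=\sum_{i\le\nu}2^{-i}|\mathrm{ord}_xc_i|/(1+h_\nu(c_i)),$$
where $h_\nu$ is the height at that level. Give $x$ the mass $w(x)/n$ times its usual weight in the product formula. The total mass is at most $2$.

Take the ultraproduct of these spaces with its Loeb measure, and set $-\log|c|_v=\lim\mathrm{ord}_xc/w(x)$. For each $c$ this ratio is bounded, so integration commutes with the limit. For $L$, use the iterated limit over $\nu$ and then $j$. ∎

Each argument below involves countably many elements. We take $E$ large enough to define them all, and statements about $v$ hold almost everywhere.

Put $\gamma_v=\max(1,|X_1|_v)$. Then $\gamma_v>1$ exactly above $X=\infty$, and $\int\log\gamma_v\,dv=1$. Call $v$ *marked* if $|\Lambda|_v<1$. Marked places are discrete on $E$, since $\Lambda$ is squarefree. Also $\int\log^+|\Lambda|_v^{-1}\,dv=1$.

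An element $c$ algebraic over $K_1$ has *size at most $s$* if $|c|_v\le\gamma_v^s$ for all $v$. Equivalently, $h(1:X_s:c)\le s$, so size is Galois invariant. For $c\in K_1$ it means that $c$ has a denominator of $X$-degree $o(n)$ and a numerator of $X$-degree at most $sn+o(n)$. Hence $\partial$ does not increase size on $K_1$.

### Three tools

A homogeneous linear system over $\mathbb F[z]$, with $S$ unknowns and coefficients of degree at most $e$, has an $\mathbb F(z)$-basis of polynomial solutions whose degrees sum to at most $Se$. This follows by splitting the kernel bundle on $\mathbb P^1$. We call it a *minimal basis*.

**Lemma 3 (Siegel's lemma).** A subspace of $K_1^M$ of dimension $r\ge1$ and Plücker height $H$ contains a nonzero vector with entries in $A_{(H+1)/r}[z]$. The same holds over $K$, without $z$.

*Proof.* At level $\nu$ the subspace is a subbundle, of degree $-(H+o(1))n$, of the trivial bundle on the $X$-line. By Riemann–Roch, its polynomial vectors of $X$-degree at most $(H+1)n/r$ form an $\mathbb F_\nu(z)$-space of dimension at least $(1-o(1))n$. A minimal basis has total $z$-degree $O(n)$, so one of its members has bounded $z$-degree. ∎

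Let $\mathcal F\subset L$ be finite. Let $U$ be a subspace of its $K_1$-span, with a fixed basis. Intersect $U$ with the module generated by $\mathcal F$ over the valuation ring of $v$, and let $i_v$ be $\log|\det|_v$ of a basis of this intersection. If $U$ is the whole span, $i_v$ is the logarithm of the largest maximal minor of $\mathcal F$.

**Lemma 4 (slope inequality).** $\int i_v\,dv\le(\dim U)\,h_*(\mathcal F)$.

*Proof.* Write $r=\dim U$ and $I=\int i_v\,dv$, and take $s>h_*(\mathcal F)$. At level $\nu$, $\mathcal F$ generates a vector bundle $\mathcal E$ on the $X$-line over $\mathbb F_\nu(z)$. The subbundle cut out by $U$ has degree $(I+o(1))n$, by Lemma 2 applied to the minors of $\mathcal F$ and of $\mathcal F$ modulo $U$.

Fix $t$ with $tn>\deg\mathcal E$. Every section of $\mathcal E(\lfloor tn\rfloor)$ is then a combination of $\mathcal F$ with coefficients of $X$-degree at most $tn$. So at least $(I+rt-o(1))n$ such combinations lie in $U$ and are independent over $\mathbb F_\nu(z)$.

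Choose their coefficient vectors from a minimal basis, and multiply by powers of $z$. This gives at least
$$N(I+rt-o(1))n-O(n)$$
combinations that are independent over $\mathbb F_\nu$ and have coefficients of $z$-degree less than $N$. The constant in $O(n)$ does not depend on $N$.

The $K$-space $U\cap K[z]_{<N}\mathcal F$ has dimension at most $rN+O(1)$. Evaluation at that many indices $j$ is injective on it, hence also at almost all levels $\nu$. We can choose these indices with $h(\mathcal F(j))<s$. Each evaluation sends our combinations into an $\mathbb F_\nu$-space of dimension at most $(t+s)n+1$. Therefore
$$N(I+rt)-O(1)\le(rN+O(1))(t+s).$$
Let $N\to\infty$. ∎

**Fact 5** ([ADH, §§6.2–6.3]). Suppose a derivation $\eta$ of a valued field of residue characteristic zero satisfies $|\eta f|\le|f|$ for all $f$. Then the same holds on every algebraic valued extension.

### Three cases

The following propositions together give the contradiction that proves Theorem B.

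**Proposition I.** $L$ is not algebraic over $K_1$. Nor is there $u\in L$, transcendental over $K_1$, with $h_*(u)=0$.

Thus $Y$ is transcendental over $K_1$, and $L$ is the function field of a smooth projective curve $\Gamma$ over $K_1$. Let $\kappa_0$ be the algebraic closure of $K_1$ in $L$. The curve has $[\kappa_0:K_1]$ conjugate geometric components. Let $U_m=H^0(\Gamma,mD)$, where $D$ is the polar divisor of $Y$.

**Proposition II.** Some derivative of $Y$ lies outside $U_1$.

**Proposition III.** If some derivative of $Y$ lies outside $U_1$, there is $u\in L$, transcendental over $K_1$, with $h_*(u)=0$.

## 4. Proof of Proposition I

Suppose $L$ is algebraic over $K(\mathbf u)$, where $\mathbf u=(z)$, or $\mathbf u=(z,u)$ with $u$ as in the statement. We apply Lemma 2 with $h_*$ to $L_E=E(z,Y,Y')$, for a large countable differential field $E\subset K$. A place $v$ is then a limit of points $x\in\mathbb P^1(\mathbb F_\nu)$. The entries of $\mathbf u$ have height zero, so they are $v$-integral.

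**Step 1.** *Let $B=\sum_{i=1}^rb_im_i(\mathbf u)$, with $b_i\in E^\times$ and distinct monomials $m_i$. Put*
$$\epsilon_j(x)=\mathrm{ord}_xB(j)-\min_i\mathrm{ord}_xb_i.$$

*(a) If $v$ is nontrivial on $E$, then $|B|_v=\max|b_i|_v$.*

*(b) If $|B|_v<\max|b_i|_v$, then $\epsilon_j(x)$ has a finite limit.*

Rescale so that the $b_i$ are coprime polynomials at each level, lying in some $A_H$. Fix $N$ and $\varepsilon>0$. The $m_i(\mathbf u)$ are independent over $K$. So every set in the ultrafilter contains a set $J$ of $N$ indices such that any $r$ of the vectors $(m_i(\mathbf u(j)))_i$ are independent, and $h(u(j))<\varepsilon$ if $u$ is present.

By Cramer's rule, at each $x$ all but $r-1$ of the numbers $\epsilon_j(x)$, $j\in J$, are bounded by an error term whose sum over $x$ is $O_N(\varepsilon)n$. Hence for $c\in E^\times$,
$$\sum_{j\in J}\sum_x\min(|\mathrm{ord}_xc|,\epsilon_j(x)^+)\le(2r\,h(c)+O_N(\varepsilon))n.\tag{2}$$

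Next we use Steinmetz's device for moving targets [Ste]. At level $\nu$, let $\mathcal A_t$ be the $\mathbb F_\nu$-span of the monomials of degree at most $t$ in the entries of the $\mathbf u(j)$, $j\in J$. Its dimension is at most $(t+1)^N$. So some $t$, bounded in terms of $N$ and $\deg B$, satisfies $\dim\mathcal A_t\le2\dim\mathcal A_{t-\deg B}$.

The space $\mathcal W=\sum b_i\mathcal A_t$ has dimension at most some $M=M(N,B)$. For each $j\in J$ it contains $B(j)\mathcal A_{t-\deg B}$, which has dimension at least $\dim\mathcal W/(2r)$.

Clear the denominators of $\mathcal A_t$. For small $\varepsilon$, this turns $\mathcal W$ into a space of polynomials of degree at most $(H+1)n$. Its Wronskian is nonzero, because the characteristic is zero or exceeds $(H+1)n$. **This is the only step that needs the characteristic to be large compared with $n$.**

The Wronskian has degree at most $(H+1)n\dim\mathcal W$. At $x\ne\infty$ it vanishes to order at least $\frac{\dim\mathcal W}{2r}\max_j(\epsilon_j(x)-M)^+$. Together with the consequence of Cramer's rule, this gives
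$$\sum_{j\in J}\sum_{x\ne\infty}(\epsilon_j(x)-M)^+\le(2r^2(H+1)+O_N(\varepsilon))n.\tag{3}$$

Since $J$ can be drawn from any set in the ultrafilter, the limits of the inner sums in (2) and (3), divided by $n$, are $O(1/N)$. Letting $N\to\infty$ in (2) proves (a). At places where $\epsilon_j(x)\to\infty$, subtracting $M$ does not change $\lim\epsilon_j(x)/w(x)$. So (3) proves (b).

**Step 2.** *If $v$ is trivial on $E$, the prime $\mathfrak p=\{G\in E[\mathbf u]:|G|_v<1\}$ is principal.*

We must exclude maximal ideals $\mathfrak m$ of $E[z,u]$. The polynomials over $K$ of degree at most $m$ that vanish at the finitely many zeros of $\mathfrak m$ form a space of dimension $\Theta(m^2)$ and height $O(m)$. By Lemma 3 it contains some $G_m\ne0$ with coefficients in $A_{O(1/m)}$. Thus $h_*(G_m(z,u))=O(1/m)$.

After enlarging $E$ countably many times, we may assume that all the $G_m$ are defined over $E$. Let $|\mathfrak m|_v$ be the largest absolute value of a fixed set of generators. Where $\mathfrak p=\mathfrak m$, we have $|G_m|_v\le|\mathfrak m|_v<1$. So the integral of $-\log|\mathfrak m|_v$ over these places is $O(1/m)$ for every $m$, and they form a null set.

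**Step 3.** *If $v$ is trivial on $E$, it is unramified in $L_E/E(\mathbf u)$.*

If $\mathfrak p=0$, then $v$ is trivial. Otherwise write $\mathfrak p=(B)$. By (b), $w(x)$ has a finite positive limit. So every nonzero element of $L_E$ has a finite order at $x$, proportional to $-\log|\cdot|_v$.

If $v$ were ramified, we would have $\mathrm{ord}_xB\ge2$, and so
$$0<\mathrm{ord}_x\partial B<\mathrm{ord}_xB.$$
Then $v$ would already be ramified in $E(\mathbf u,\partial\mathbf u)/E(\mathbf u)$. For $\mathbf u=(z)$ this extension is trivial.

For $\mathbf u=(z,u)$, consider the minimal relation $\Phi(z,u,\partial u)=0$ over $K$. Its coefficient vector is determined, up to scale, by evaluation at a bounded number of indices $j$. Since $h_*(u)=h_*(\partial u)=0$, these evaluations can be chosen with arbitrarily small height. So the coefficient vector has height zero.

Normalize one coefficient to $1$. The leading coefficient and discriminant of $\Phi$ in its last variable then have $h_*=0$, so they are $v$-units. The extension is therefore unramified at $v$.

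**Step 4.** Extend the partial derivatives $\eta_z,\eta_u$ from $K(\mathbf u)$ to $L$. Let $W$ be $\eta_z^{\ell+1}Y$ or, if $u$ is present, $\eta_uY$. Both operators kill $y$.

If $v$ is trivial on $E$, Steps 2 and 3 show that these derivations preserve its valuation ring. So $|W|_v\le1$. Otherwise $v$ is the Gauss valuation on $E(\mathbf u)$, by (a), and Fact 5 gives
$$|W|_v\le\min(|Y|_v,|Y-y|_v)\le\gamma_v^\rho.$$
The agreement hypothesis says that
$$\int_{\text{marked}}\log\max(|\Lambda|_v,|Y-y|_v)\,dv\le-a.$$
If $W\ne0$, we would get $0=\int\log|W|_v\,dv\le\rho-a<0$. Hence $W=0$.

Thus $Y$ is a polynomial in $z$ of degree at most $\ell$. Its coefficients are algebraic over $K$, so they lie in $K$. Then $\ell+2$ of the pairs $(z_j,P_j)$ lie on a code curve at almost every level, a contradiction. ∎

## 5. Proof of Proposition II

From now on $v$ ranges over places of $K_1$ or of a finite extension. Let $\mathbf k$ denote a complete, algebraically closed, nontrivially valued extension of $(E,|\cdot|_v)$.

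Suppose all $Y^{(i)}$ lie in $U_1$. Apply Lemma 4 to $\{1,Y,\dots,Y^{(N)}\}\subset R_\rho$ and let $N\to\infty$. By monotone convergence, the modules generated by these sets stay bounded at almost every $v$. At a marked place they therefore stabilize, say to $M_v$.

By the Chinese remainder theorem, choose polynomials of degree less than $ln$ with
$$a_{l,i}\equiv\frac{(x-X)^i}{i!},\qquad y_{l,k}\equiv y_k(x)\pmod{(X-x)^l}$$
for all $x\in\mathcal D$. Put
$$Y_l=\sum_{i<l}a_{l,i}Y^{(i)}-\sum_kz^ky_{l,k}\in R_{l+\rho}.$$
By Taylor's formula, $Y_l(j)$ vanishes to order $l$ at every agreement point of $P_j$. Therefore
$$h_*(Y_l:\Lambda^l)\le(1-a)l+\rho.\tag{4}$$

Also $Y_1=Y-y$, and $Y_{l+1}-Y_l\in\Lambda^lM_v$ at marked $v$. So $Y_l$ converges to some $Y_\infty\in U_1\otimes\mathbf k$. Let $\theta_v$ be the fraction of the components of $\Gamma_{\mathbf k}$ on which $Y_\infty$ vanishes identically, and put
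$$\theta=\int_{\text{marked}}\theta_v\log|\Lambda|_v^{-1}\,dv.$$
We show that $a\le\theta\le\rho$, which is a contradiction.

**Proof that $\theta\ge a$.** Let $\mathbf b'$ and $\mathbf b$ be bases of $U_m$ and $U_{m+1}$, of sizes $r'$ and $r$. Apply Lemma 4 to $\mathcal F=Y_l\mathbf b'\cup\Lambda^l\mathbf b$ and $U=U_{m+1}$.

The quantity $i_v-rl\log|\Lambda|_v$ is nonnegative everywhere and has the same integral as $i_v$. At marked $v$, multiplication by $Y_\infty$ has rank $(1-\theta_v)r'$ on $U_m\otimes\mathbf k$. So for large $l$ this quantity is at least
$$(1-\theta_v)r'l\log|\Lambda|_v^{-1}-O_{v,m}(1).$$
Divide by $l$ and let $l\to\infty$. Fatou's lemma and (4) give $(1-\theta)r'\le(1-a)r$. Finally, $r/r'\to1$ as $m\to\infty$.

**Proof that $\theta\le\rho$.** Let $k_1,\dots,k_c$ be a basis of $\kappa_0/K_1$. Let $\mathcal F$ consist of the $k_b$ times the monomials of degree $m$ in $1,X_\rho,Y,\dots,Y^{(m)}$. Then $h_*(\mathcal F)\le m\rho+O(1)$.

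Let $U$ have basis $k_bY^i$, for $1\le b\le c$ and $0\le i\le m$. We have $i_v\ge0$ everywhere. Above infinity, the elements $k_bX_\rho^{m-i}Y^i$ give $i_v\ge\frac12cm^2\rho\log\gamma_v$.

Now let $v$ be marked and $m$ large. If $Y_\infty$ vanishes on a component with idempotent $e\in\kappa_0\otimes\mathbf k$, then $e(Y-y)\in\Lambda eM_v$. So the module generated by $\mathcal F$ contains $\lambda e(Y-y)^i\Lambda^{-i}$ for all $i\le m$, with a scalar $\lambda\ne0$ independent of $m$. For the other components it contains $\lambda e(Y-y)^i$. Hence
$$i_v\ge\tfrac12cm^2\theta_v\log|\Lambda|_v^{-1}-O_v(m).$$
Lemma 4 and Fatou's lemma give $(\rho+\theta)/2\le\rho$. ∎

## 6. Proof of Proposition III

### 6.1 Expansions at movable singularities

Let $\delta$ be a closed point of $\Gamma$, with completion $L_\delta=\kappa_\delta((\pi))$. Here $\partial$ acts as the derivative of the coefficients plus $(\partial\pi)\,d/d\pi$. Put $e_\delta=1-\mathrm{ord}_\delta\partial\pi$.

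If $e_\delta\le0$, then $\partial$ never lowers the order at $\delta$. If $e_\delta\le1$, then $\partial$ preserves the local ring; this holds at all but finitely many points. Let
$$\Pi=\{\delta:e_\delta\ge2\}\cup\{\text{poles of }Y\text{ with }e_\delta=1\}.$$
If $\Pi$ were empty, all derivatives of $Y$ would lie in $U_1$. So $\Pi\neq\emptyset$.

For $\delta\in\Pi$, successive approximation gives $\tau\in L_\delta$ of order $e_\delta$ with $\partial\tau=1$. It also gives a unique lift $\hat c$ of each $c\in\kappa_\delta$ with $\partial\hat c=0$. After a finite extension of the coefficients, each $f\in L$ has an expansion
$$f=\sum_{\alpha\in\mathbb Z/e_\delta}\hat c_{\alpha,\delta}(f)\,\tau^\alpha,$$
which $\partial$ differentiates term by term. One may think of $\tau$ as $X$ minus the position of the singularity.

Every $\delta\in\Pi$ is a pole of some $Y^{(i)}$. Otherwise $Y$ has only nonnegative integer exponents, as do the elements of $K_1$. Then all of $L$ has integer exponents, so $e_\delta=1$ and $\delta\notin\Pi$.

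Let $V$ be the ring of functions regular outside $\Pi$. It is closed under $\partial$. Some element of $R$ has a pole at every point of $\Pi$, so every element of $V$ has a nonzero $K_1$-multiple in $R$.

Let $V_\alpha$ consist of the $f\in V$ with all exponents at least $-\alpha$, and put $\mathrm{top}_\alpha f=(c_{-\alpha,\delta}(f))_{\delta\in\Pi}$. Then
$$\mathrm{top}_{\alpha+1}\partial f=-\alpha\,\mathrm{top}_\alpha f.$$
By Riemann–Roch, $\dim V_{\alpha+1}=\dim V_\alpha+r$ for large $\alpha$, where $r=\sum_{\delta\in\Pi} e_\delta[\kappa_\delta:K_1]$.

By differentiating finitely many functions repeatedly and rescaling by rationals, we obtain a $K_1$-basis $g_1,g_2,\dots$ of $V$ with three properties:

- it is adapted to the filtration;
- its top vectors are eventually periodic in $\alpha$, with period one;
- it lies in a single $R_{s_0}$.

**Lemma 6.** If $f\in V_k\cap R_s$ and $k\in\mathbb N$, the entries of $\mathrm{top}_kf$ have size at most $rs$.

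*Proof.* Multiplication by $\mathrm{top}_kf$ acts on the top vectors of one period. Its eigenvalues $\lambda_1,\dots,\lambda_r$ are the conjugates of its entries. Put $\mu_v=\prod\max(1,|\lambda_i|_v)$.

Apply Lemma 4 to $U=V_m$ and the family consisting of the $g_i$ and $X_{ls}g_i$ for $g_i\in V_m$, and the $f^lg_i$ for $g_i\in V_{m-lk}$. This family lies in $R_{ls+s_0}$. Clearly $i_v\ge ls\dim V_m\log\gamma_v$.

Choose an integer $t$ with $|\lambda_i^l+t|_v=\max(1,|\lambda_i|_v^l)$ for all $i$. For all but boundedly many basis vectors $g_i$, there is a basis vector $g_i^-$ with the same top vector, $lk$ periods earlier. Replace $g_i$ by $f^lg_i^-+tg_i$. This change is block triangular, so $i_v\ge l(m-O_l(1))\log\mu_v$.

Let $m\to\infty$ and then $l\to\infty$. We obtain
$$\int\max(rs\log\gamma_v,\log\mu_v)\,dv\le rs,$$
so $\mu_v\le\gamma_v^{rs}$. ∎

The next lemma lets us turn any coefficient into a leading coefficient. Write $(\alpha)_i$ for the falling factorial, and let $\mathbb N$ include $0$.

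**Lemma 7.** Let $(\alpha_0,\beta_0)\in\mathbb Q^2$ with $\beta_0<0$. Let $S\subset\mathbb Q^2$ be a finite set of pairs $(\alpha,\beta)$ with $\alpha<\alpha_0$. For all large $N$ there are rationals $p_i$ such that $\sum_ip_i(\alpha)_i(\beta)_{N-i}$ vanishes on $S$ but not at $(\alpha_0,\beta_0)$.

*Proof.* For a transcendental real $\xi$, consider the sequences
$$\sigma_{\alpha,\beta}(i)=\frac{(-1)^i(\alpha)_i}{(\xi+\beta)(\xi+\beta+1)\cdots(\xi+\beta+i-1)}.$$
If $\alpha\in\mathbb N$, the sequence vanishes exactly for $i>\alpha$. Otherwise it is a nonzero multiple of the quotient of the gamma function at $i-\alpha$ and at $i+\xi+\beta$. As a function of complex $i$, this quotient is holomorphic for $\mathrm{Re}\,i>\alpha$, has a pole at $\alpha$, and grows polynomially in a right half-plane.

Suppose $\sigma_{\alpha_0,\beta_0}$ lay in the span of the sequences indexed by $S$. In the resulting relation, the sum of the terms with $\alpha\notin\mathbb N$ vanishes at all large integers. By Carlson's theorem it vanishes identically. If $\alpha_0\notin\mathbb N$, this contradicts the pole at $\alpha_0$. If $\alpha_0\in\mathbb N$, evaluating the relation at $i=\alpha_0$ gives a contradiction.

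So a finitely supported functional over $\mathbb Q(\xi)$ kills the sequences indexed by $S$ and takes the value $1$ on $\sigma_{\alpha_0,\beta_0}$. Specialize $\xi=1-N$, and use $(\beta)_N\sigma_{\alpha,\beta}(i)=(-1)^i(\alpha)_i(\beta)_{N-i}$. ∎

Fix an integer $k\ge1$ and $g\in V_k\cap R_{s_1}$ with every entry of $\mathrm{top}_kg$ nonzero.

**Lemma 8.** If $f\in V\cap R_s$, every $c_{\alpha,\delta}(f)$ has size at most $rs$.

*Proof.* Apply Lemma 7 to the pair $(\alpha,-k)$, taking for $S$ all other pairs of exponents of $f$ and $g$ with sum at most $\alpha-k$. The function
$$\sum_ip_i\,\partial^if\,\partial^{N-i}g\in R_{s+s_1}$$
lies in $V_{N+k-\alpha}$. Its top entries are nonzero rational multiples of $c_{\alpha,\delta}(f)c_{-k,\delta}(g)$. Lemma 6, applied to a suitable power, gives
$$\sup_\alpha|c_{\alpha,\delta}(f)|_v\le\gamma_v^{r(s+s_1)}/|c_{-k,\delta}(g)|_v.$$
The supremum norm is multiplicative on bounded Laurent series. Apply this bound to $f^l$, take $l$-th roots and let $l\to\infty$. ∎

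### 6.2 The unit disc

The algebra $\prod_{\delta\in\Pi}L_\delta$ has rank $r$ over $K_1((\tau))$. Let $\chi_f$ be the characteristic polynomial of $f$.

For $f\in V\cap R_s$, Lemma 8 shows that the $i$-th coefficient of $\chi_f$ is a series $\sum\hat a_m\tau^m$ with $a_m\in K_1$ of size at most $irs$. Now $\hat a=\sum_t(-\tau)^t\partial^ta/t!$, and $\partial$ does not increase size on $K_1$. So the ordinary coefficients of this series in $K_1((\tau))$ obey the same bound.

Fix $v$. Let $\mathcal K$ be the fraction field of the Laurent series over $\mathbf k$ with bounded coefficients. Give it the supremum norm, and extend the norm to $\overline{\mathcal K}$. The $r$ conjugate expansions define a Galois-stable collection of points $p_1,\dots,p_r\in\Gamma(\overline{\mathcal K})$, none defined over $\mathbf k$.

For $f\in V$ put $\|f\|_v=\max_i|f(p_i)|$. Then
$$\|f\|_v\le\gamma_v^{rs}\quad(f\in R_s),\qquad|\mathrm{top}_\alpha f|_v\le\|f\|_v\quad(f\in V_\alpha).\tag{5}$$
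For the second inequality, set $\tau=0$ in the polynomial whose roots are the $\tau^\alpha f(p_i)$.

For a rational differential $\omega$ on $\Gamma_{\mathbf k}$, put $\mathrm{Tr}\,\omega=\sum_ip_i^*\omega/d\tau\in\mathcal K$. Differentials here are $\mathbf k$-linear. The coefficient of $\tau^{m-1}$ in $\mathrm{Tr}\,\omega$ is
$$\langle\tau^{-m},\omega\rangle:=\sum_{\text{points above }\Pi}\mathrm{Res}(\tau^{-m}\omega).$$

Call $\omega$ *integral* if it is a section of the dualizing sheaf of a semistable model of $\Gamma_{\mathbf k}$, with at most simple poles along disjoint sections through the smooth locus.

Call a $\mathbf k$-point $q$ outside $\Pi$ *hit* if there is $\tau_0\in\mathbf k$, with $0<|\tau_0|<1$, such that $f(q)$ is a root of $\chi_f|_{\tau=\tau_0}$ for all $f\in V$.

**Lemma 9.** If $\omega$ is integral and none of its poles outside $\Pi$ is hit, then $|\langle\tau^{-m},\omega\rangle|\le1$ for all $m$.

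*Proof.* Each $p_i$ extends to the model. Étale locally near its reduction, $\omega=\phi\,dx/x$ with $\phi$ regular. The $\mathbf k$-linear derivation $d/d\tau$ does not increase norms on $\mathcal K$. So Fact 5 gives $|p_i^*\omega/d\tau|\le1$, and hence $|\mathrm{Tr}\,\omega|\le1$.

At any $\tau_0$ in the punctured open unit disc, the $p_i$ specialize to hit points, where $\omega$ is regular. So each $p_i^*\omega/d\tau$ has Puiseux order greater than $-1$ at $\tau_0$. Their sum is meromorphic, so it has no pole there.

Thus $\mathrm{Tr}\,\omega$ is analytic on the punctured disc. Its Laurent coefficients are then bounded by its norm. ∎

### 6.3 Construction of $u$

**Lemma 10.** There is a nonzero finite sum $\psi=\sum_{m\ge1}a_m\tau^{-m}$, with $a_m\in K_1$ of height zero, such that $\langle\psi,\omega\rangle=0$ for every regular differential $\omega$ on $\Gamma$.

*Proof.* Put $w_m=\langle\tau^{-m},\cdot\rangle\in H^0(\Gamma,\Omega^1)^\vee$. If all $w_m$ vanish, take $\psi=\tau^{-1}$. Otherwise choose $t$ of them forming a basis of their span, and expand one further $w_m$ in this basis. It suffices to show that each coefficient $c$ of this expansion has height zero.

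After a finite extension, $\Gamma$ is the fiber at a point $x$ of a family of semistable curves over a projective $\mathbb Q$-variety. For this, use a projective finite cover of the moduli stack of stable one-pointed curves, with one factor for each geometric component. By Fujita's semipositivity theorem [Fuj], the Hodge bundle $\mathbb E$ of such a family is nef.

By Lemma 9, each $w_m$ is an integral vector of $\mathbb E_x^\vee$ at every $v$. Let $W$ be the wedge product of the chosen basis. By Cramer's rule, both $W$ and $cW$ are integral.

Fix an ample line bundle $\mathcal H$. For each $l$ there is $l'\ge1$ such that $\mathrm{Sym}^{ll'}(\wedge^t\mathbb E)\otimes\mathcal H^{l'}$ is globally generated. Pair a suitable global section with $W^{ll'}$ to obtain a nonzero $\lambda\in\mathcal H_x^{l'}$.

The absolute values are trivial on $\mathbb Q$, so both $\lambda$ and $c^{ll'}\lambda$ are integral everywhere. The product formula gives $ll'h(c)\le l'h_{\mathcal H}(x)$. Let $l\to\infty$. ∎

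By Serre duality there is $u\in V$ such that $u-\psi$ is regular at every point of $\Pi$. It has a pole, so it is transcendental over $K_1$. Subtract an element of $\kappa_0$ so that, on each geometric component, the values of $u-\psi$ at the points above $\Pi$ sum to zero.

**Lemma 11.** $\|u\|_v\le1$ for all $v$.

*Proof.* Let $\mathbf k'$ be the completion of $\overline{\mathcal K}$, and regard $q=p_i$ as a $\mathbf k'$-point. Repeat §6.2 over $\mathbf k'$, with a fresh variable $\tau$.

We first show that $q$ is not hit. Suppose it is hit by $\tau_0$. Then $\tau_0\notin\mathbf k$, since $q$ is not defined over $\mathbf k$. As $\mathbf k$ is complete, $\tau_0$ has positive distance from $\mathbf k$.

Consider $f=\partial^mg$, and put $N=k+m$. By (5), $|f(q)|$ is bounded independently of $m$. The $i$-th coefficient of $\chi_f$ is $\tau^{-iN}H_i(\tau)$, where the $H_i\in\mathbf k[[\tau]]$ are bounded independently of $m$. Moreover $|H_r(0)|$ is a nonzero constant independent of $m$.

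Hence $H_r$ has boundedly many zeros in $|\tau|\le|\tau_0|$, all lying in $\mathbf k$. By Weierstrass preparation, $|H_r(\tau_0)|$ is bounded below independently of $m$. For large $m$, the constant term of $\chi_f$ therefore strictly dominates all other terms of $\chi_f(f(q))|_{\tau=\tau_0}$. So $f(q)$ is not a root, a contradiction.

Now take a semistable model marked by $q$ and the points above $\Pi$. Suppose $t$ of the latter lie on the component of $q$. Any integral residues summing to zero on a connected model are realized by an integral differential. So there is an integral $\omega$ with residue $-1$ at $q$ and $1/t$ at each of these $t$ points, and equal to zero on the other components.

The residue theorem for $u\omega$, with our normalization, gives $u(q)=\langle\psi,\omega\rangle$. Lemmas 9 and 10 now give $|u(q)|\le1$. ∎

### 6.4 The height of $u$

There is an integrable function $\log C_v$, independent of $m$, such that any $N=\dim V_m$ elements of $V_m$ satisfy
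$$|\det(f_1,\dots,f_N)|_v\le\big(C_v\max_i\|f_i\|_v\big)^N\tag{6}$$
in the basis $(g_i)$. To see this, triangularize by row operations over the valuation ring. These do not increase $\max\|f_i\|_v$. Each diagonal entry is then a coordinate of a top vector in one of finitely many bases, so (5) applies.

Fix $l$, and suppose $u\in V_t$. Consider the graph of multiplication by $u^l$ from $V_m$ to $V_{m+lt}$. Each of its Plücker coordinates is, up to sign, a determinant of vectors taken from the $g_i$ and the $u^lg_i$. By (5), (6) and Lemma 11, its height is at most $s_2\dim V_{m+lt}$, with $s_2$ independent of $l$ and $m$.

Take $m$ so large that $\dim V_{m+lt}\le2\dim V_m$. Lemma 3 gives $f\ne0$ such that both $f$ and $u^lf$ lie in $R_{s_0+2s_2+1}$. Hence
$$l\,h_*(u)=h_*(f:u^lf)\le s_0+2s_2+1$$
for every $l$, and $h_*(u)=0$. This proves Proposition III and completes the proof of Theorem B. ∎

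## References

- [ADH] M. Aschenbrenner, L. van den Dries, J. van der Hoeven. *Asymptotic Differential Algebra and Model Theory of Transseries.* Princeton, 2017.
- [AGG] O. Alrabiah, R. Goyal, V. Guruswami. Combinatorial limitations of list-decoding Reed–Solomon codes. arXiv:2611.07607.
- [AGL] O. Alrabiah, V. Guruswami, R. Li. Randomly punctured Reed–Solomon codes achieve list-decoding capacity over linear-sized fields. STOC 2024.
- [BCHKS] E. Ben-Sasson, D. Carmon, U. Haböck, S. Kopparty, S. Saraf. On proximity gaps for Reed–Solomon codes. ECCC TR25-169.
- [BCIKS] E. Ben-Sasson, D. Carmon, Y. Ishai, S. Kopparty, S. Saraf. Proximity gaps for Reed–Solomon codes. J. ACM, 2023.
- [BCPZZ] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005.
- [BDHS] I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz. Globally valued fields: foundations. Preprint, 2024.
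- [BGKS] E. Ben-Sasson, L. Goldberg, S. Kopparty, S. Saraf. DEEP-FRI: sampling outside the box improves soundness. ITCS 2020.
- [BGM] J. Brakensiek, S. Gopi, V. Makam. Generic Reed–Solomon codes achieve list-decoding capacity. STOC 2023.
- [CWYZ] A. Chiesa, G. Weissenberg, E. Yogev, K. Z. Zheng. Affine combiners for Reed–Solomon proximity gaps. arXiv:2611.15128.
- [DKT] Dao, Kominers, Thaler. Preprint, 2026. Theorem 1.1, as reported in [CWYZ, §1.2].
- [Fuj] T. Fujita. On Kähler fiber spaces over curves. J. Math. Soc. Japan 30, 1978.
- [Gab] A. Gabizon. Preprint, 2026. As reported in [CWYZ, §1.2].
- [Jer] F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes. arXiv:2609.05870.
- [Ste] N. Steinmetz. Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes. J. Reine Angew. Math. 368, 1986.
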